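\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
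\newcommand{\ka}{\kappa}

\begin{document}

\title{Factorization and uniform rectifiability\\ of $p$-admissible measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}.
We show that a measure on a closed subset of $\R^n$ is doubling and supports a
$p$-Poincar\'e inequality, $p>1$, if and only if it is given by a Muckenhoupt
$A_p$ weight with respect to a doubling measure supporting a $1$-Poincar\'e
inequality. In particular, on such sets the exponent can always be lowered to
$1$ by a change of weight. This fails in general metric spaces. On $\R^2$ we
obtain, for each $p$, a description of all $p$-admissible measures which does
not involve test functions.

The proof rests on a corona decomposition for Lipschitz maps on complete
doubling spaces with a Poincar\'e inequality. It also yields a quantitative
form of Cheeger's conjecture in all such spaces, and shows that Ahlfors regular
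subsets of $\R^n$ supporting a Poincar\'e inequality with any finite exponent
are uniformly rectifiable.
}

\section{Introduction}

Nonlinear potential theory on weighted $\R^n$, as in
Heinonen--Kilpel\"ainen--Martio~\cite{HKM}, and on metric spaces, as in
Bj\"orn--Bj\"orn~\cite{BB}, is built on the following class of measures.
See Section~\ref{sect-metric} for the precise definitions.

\begin{deff}
Let $1\le p<\infty$. We call a measure on a complete metric space $X$
\emph{$p$-admissible} when it satisfies both the doubling condition and a
$p$-Poincar\'e inequality on $X$.
\end{deff}

On $\R$ these measures are known exactly. By
Bj\"orn--Buckley--Keith~\cite{BBK} they are the measures $w\,dx$ with
$w\in A_p$, and Bj\"orn--Bj\"orn--Shanmugalingam~\cite{BBS} proved the local
counterpart. This description breaks down on $\R^n$, $n\ge2$, where
$|x|^\alpha\,dx$ is $p$-admissible for every $\alpha>-n$. Closed subsets of
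$\R^n$ offer many more examples, including carpets without interior points
and sets made of pieces of different dimensions.

One construction works in every space: if $\nu$ is $1$-admissible and $w$ is
an $A_p$ weight with respect to $\nu$, then $w\,d\nu$ is $p$-admissible, see
Bj\"orn~\cite[Theorem~4]{JB}. Our main result says that in Euclidean spaces
there are no other examples.

\begin{thm}\label{thm-main}
Let $1<p<\infty$ and let $\mu$ be a measure on a closed set $X\subset\R^n$,
equipped with the Euclidean distance. The following conditions are equivalent,
with quantitative control of the constants\/\textup{:}
\begin{enumerate}
\item[\rm(i)] $\mu$ is $p$-admissible on $X$\textup{;}
\item[\rm(ii)] $d\mu=w\,d\nu$, where $\nu$ is $1$-admissible on $X$ and
$w\in A_p(\nu)$\textup{;}
\item[\rm(iii)] $d\mu=v^{1-p}\,d\nu$, where $\nu$ is $1$-admissible on $X$ and
$v\in A_1(\nu)$.
\end{enumerate}
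In particular, if $X$ carries a $p$-admissible measure for some $p<\infty$,
then it carries a $1$-admissible measure with the same null sets.
\end{thm}

The $1$-Poincar\'e inequality is a relative isoperimetric inequality. Thus
every $p$-Poincar\'e inequality for a doubling measure on a closed Euclidean
set comes from an isoperimetric inequality and H\"older's inequality.
Condition~(iii) is an analogue of the factorization of $A_p$ weights due to
Jones~\cite{Jones}. For $X=\R$, the theorem in~\cite{BBK} says that Lebesgue
measure can always serve as $\nu$ in~(ii). In higher dimensions $\nu$ has to
depend on $\mu$, and in general metric spaces it need not exist, see
Examples~\ref{ex-depends} and~\ref{ex-Schioppa}.

For $n\ge3$ we do not describe the $1$-admissible measures any further. In the
plane this can be done, which gives the following characterization.

\begin{cor}\label{cor-plane}
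Let $1<p<\infty$. A measure $\mu$ on $\R^2$ is $p$-admissible if and only if
$d\mu=w\,d\nu$, where $w\in A_p(\nu)$ and $\nu$ is a doubling measure such that
\begin{equation}\label{eq-chain}
\frac{\nu(B(x_0,r))}{r}\le C\sum_{j=0}^m\frac{\nu(B(x_j,\eps))}{\eps}
\end{equation}
whenever $0<\eps\le r=|x_m-x_0|$ and $|x_j-x_{j-1}|\le\eps$ for $j=1,\dots,m$.
\end{cor}

The proof of Theorem~\ref{thm-main} requires scale invariant information about
the structure of admissible measures. The infinitesimal structure is well
understood. Cheeger~\cite{Cheeger} constructed Lipschitz charts $f:U\to\R^n$
in every space with a $p$-admissible measure, and conjectured that their
images have positive Lebesgue measure. De~Philippis--Marchese--Rindler~\cite{DMR}
confirmed this by showing that $f_\#(\mu|_U)$ is absolutely continuous. Their
proof, based on De~Philippis--Rindler~\cite{DR}, gives no bounds. We obtain
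the following quantitative version, in which $X$ need not be Euclidean.

\begin{thm}\label{thm-Cheeger}
Let $\mu$ be $p$-admissible on a complete metric space $X$, and let
$f:X\to\R^n$ be $1$-Lipschitz. Let $0<\de<1$, let $B$ be a ball of radius
$r\le\diam X$, and let $E\subset B$ be a measurable set such that
\[
\sup_{y\in B(x,\rho)}|\xi\cdot(f(y)-f(x))|>\de\rho
\quad\text{whenever } x\in E,\ 0<\rho\le r\text{ and }|\xi|=1.
\]
Then
\[
\frac{\mu(E)}{\mu(B)}\le C\biggl(\frac{|f(E)|}{r^n}\biggr)^{\theta},
\]
where $|\cdot|$ is the outer Lebesgue measure and $C,\theta>0$ depend only on
$n$, $p$, $\de$ and the doubling and Poincar\'e constants.
\end{thm}

As the estimate also applies to subsets of $E$, the measure $f_\#(\mu|_E)$ has
a density in $L^s$ for some $s>1$. By the results in~\cite{Cheeger}, the domain
of a chart is a countable union of such sets $E$ and a null set, so the theorem
in~\cite{DMR} is recovered.

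For $X\subset\R^n$ we prove more. Outside a Carleson family of scales and
locations, $X$ is close to a plane and $\mu$ is comparable to a multiple of
Lebesgue measure on it. The plane, its dimension and the multiple only need to
be changed on a Carleson family. This is Theorem~\ref{thm-flat}, which assumes
nothing beyond $p$-admissibility. It has the following special case.

\begin{thm}\label{thm-UR}
If an Ahlfors $d$-regular measure on a closed set $X\subset\R^n$ is
$p$-admissible for some $p<\infty$, then $d$ is an integer and $X$ is uniformly
$d$-rectifiable.
\end{thm}

For integers $d\ge2$ and $p\le d$ this is due to Azzam~\cite{Azzam}, whose proof
uses the Loewner property. Hyde--Villa--Violo~\cite{HVV} recently showed that
bounded uniformly rectifiable sets are contained in Ahlfors regular subsets of
$\R^{n+1}$ supporting a $1$-Poincar\'e inequality. There the exponent is
improved by enlarging the set, while Theorem~\ref{thm-main} keeps the set and
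changes the weight.

The proofs go as follows. By duality, the Poincar\'e inequality provides vector
fields with bounded divergence (cf.\ F\"assler--Orponen~\cite{FO} for $p=1$).
We collect independent directions one at a time, as in Bate~\cite{Bate}
and~\cite{Azzam}, and use martingale estimates to keep the averages of the
fields almost constant on the trees of a corona decomposition in the sense of
David--Semmes~\cite{DS}. On each tree, a Calder\'on--Zygmund estimate bounds the
density of $\mu$. This step adapts a perturbation idea from~\cite{DR} and
Arroyo-Rabasa--De~Philippis--Hirsch--Rindler--Skorobogatova~\cite{ADHRS}, see
also Bate--Orponen~\cite{BO}. The estimates in~\cite{ADHRS} need pointwise
control of the directions, whereas we only control averages down to a variable
scale. The Euclidean $1$-Poincar\'e inequality can then be used within each
tree. The errors form a sparse operator, which we absorb into a weight using
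the iteration of Rubio de Francia~\cite{RdF}.

\section{Metric spaces}\label{sect-metric}

Let $(X,d)$ be a complete metric space with at least two points. Measures on
$X$ are Borel measures which are positive and finite on balls. Balls are open,
and $\la B(x,r)=B(x,\la r)$. We write $u_E=\fint_Eu\,d\mu$ for mean values. On
subspaces of $\R^n$, mean values are taken with respect to Lebesgue measure.
In both settings $\M$ is the noncentred maximal operator and
$\M_tg=(\M|g|^t)^{1/t}$.

The measure $\mu$ is \emph{doubling} if $\mu(2B)\le C\mu(B)$ for every ball $B$.
It supports a \emph{$p$-Poincar\'e inequality} if there are $C$ and $\la\ge1$
such that
\[
\fint_B|u-u_B|\,d\mu\le Cr\biggl(\fint_{\la B}(\Lip u)^p\,d\mu\biggr)^{1/p}
\]
for every ball $B$ of radius $r$ and every Lipschitz function $u$, where
$\Lip u(x)=\limsup_{y\to x}|u(y)-u(x)|/d(x,y)$. For doubling $\mu$ this agrees
with the definition by upper gradients, see Keith~\cite[Theorem~2]{Keith}.
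A weight $w>0$ belongs to $A_p(\nu)$, $p>1$, respectively $A_1(\nu)$, if for all
balls $B$,
\[
\fint_Bw\,d\nu\,\biggl(\fint_Bw^{1/(1-p)}\,d\nu\biggr)^{p-1}\le C,
\quad\text{respectively}\quad
\fint_Bw\,d\nu\le C\essinf_Bw.
\]

\emph{Unless otherwise stated, $\mu$ is $p$-admissible, $1<p<\infty$, and
$q=p/(p-1)$.} Assuming $p>1$ is no restriction in Theorems~\ref{thm-Cheeger}
and~\ref{thm-UR}, by H\"older's inequality. The \emph{data} are $n$, $p$ and the
doubling and Poincar\'e constants. Constants $C$ and $c>0$ depend on the data
and on the parameters indicated. We use the following known facts.

The space $X$ is connected, and so there is $\sigma>0$ such that
\begin{equation}\label{eq-rev}
\mu(B(x,\rho))\le C(\rho/r)^\sigma\mu(B(x,r))
\quad\text{for }0<\rho\le r\le2\diam X,
\end{equation}
see \cite[Chapters~3 and~4]{BB}. By Keith--Zhong~\cite{KZ}, $\mu$ is
$s$-admissible for some $1<s<p$, with $s$ and the constants depending only on
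the data. By Cheeger~\cite[Theorem~4.38]{Cheeger}, there are an integer $N$ and
a linear map $D$ from Lipschitz functions to $L^\infty(X;\R^N)$ which obeys the
chain rule for compositions with $C^1$ functions of several variables and
satisfies
\[
c\Lip u\le|Du|\le\Lip u\quad\text{a.e.}
\]

A \emph{field} is a function $b\in L^1(X;\R^N)$. We let
$\|\dvg b\|\in[0,\infty]$ be the least constant such that
\[
\biggl|\int_XDu\cdot b\,d\mu\biggr|\le\|\dvg b\|\int_X|u|\,d\mu
\quad\text{for all Lipschitz }u.
\]
If $f:X\to\R^n$ is $1$-Lipschitz, then
$Df\cdot b:=(Df_1\cdot b,\dots,Df_n\cdot b)$ satisfies $|Df\cdot b|\le|b|$ a.e.

\begin{lem}\label{lem-field}
Let $B$ be a ball of radius $r$, and let $E,F\subset B$ have measure at least
$\eps\mu(B)$. Then there is a field $b$, vanishing outside $\la B$, such that
\[
u_E-u_F=r\fint_{\la B}Du\cdot b\,d\mu\quad\text{for all Lipschitz }u.
\]
Moreover, $\fint_{\la B}|b|^q\,d\mu\le C$ and $\|\dvg b\|\le C/r$, where $C$
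depends on $\eps$.
\end{lem}

\begin{proof}
The Poincar\'e inequality gives
$|u_E-u_F|\le Cr(\fint_{\la B}|Du|^p\,d\mu)^{1/p}$. Hence
$Du\mapsto(u_E-u_F)/r$ is a well-defined bounded functional on a subspace of
$L^p(\la B;\R^N)$, and the Hahn--Banach theorem provides $b$ with the stated
$L^q$ bound. The divergence bound holds since
$\mu(\la B)|u_E-u_F|\le C\int_X|u|\,d\mu$.
\end{proof}

\section{Dyadic cubes and trees}

By Christ~\cite[Theorem~11]{Christ}, there are constants $0<\tau\le\frac12$,
$0<c_0\le1$, $C_0$ and $\gamma>0$, and for each integer $j$ a generation of
disjoint open \emph{cubes} $Q$ of \emph{size} $\ell(Q)=C_0\tau^j$, with the
following properties. Each generation covers $X$ up to a null set. Each cube
is contained in one cube of the previous generation, its parent. Finally,
$B(x_Q,c_0\ell(Q))\subset Q\subset B_Q:=B(x_Q,\ell(Q))$ for some $x_Q$, and
\begin{equation}\label{eq-small-bdy}
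\mu(\{x\in Q:\dist(x,X\setminus Q)\le\eps\ell(Q)\})\le C\eps^\gamma\mu(Q)
\quad\text{for }\eps>0.
\end{equation}
We only use the family $\D$ of cubes of size at most $\diam X$. Cubes from
different generations are regarded as different, and for cubes the notation
$R\subset Q$ includes the requirement $\ell(R)\le\ell(Q)$. We fix
\[
A=10/\tau,
\]
and note that $AB_R\subset AB_Q$ if $R\subset Q$. For $K\ge1$, the family
\[
\N_K(Q)=\{R\in\D:\ell(Q)/K\le\ell(R)\le K\ell(Q)\text{ and }
d(x_R,x_Q)\le K\ell(Q)\}
\]
consists of boundedly many cubes, all with measure comparable to $\mu(Q)$.

A family $\cS\subset\D$ is \emph{Carleson} if
$\sum_{R\in\cS,\,R\subset Q}\mu(R)\le C\mu(Q)$ for all $Q\in\D$.
A \emph{tree} $\T$ with \emph{top} $T\in\T$ is a family of subcubes of $T$ such
that $R\in\T$ and $R\subset Q\subset T$ imply $Q\in\T$. A \emph{corona
decomposition} of $\D$, or of a tree, is a partition into trees whose tops form
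a Carleson family. The \emph{boundary} of a tree is
\[
\partial_K\T=\{Q\in\T:\ell(Q)\ge\ell(T)/K\text{ or }\N_K(Q)\not\subset\T\}.
\]

\begin{lem}\label{lem-trees}
The following hold, with quantitative control of the constants.
\begin{enumerate}
\item[\rm(a)] $\D$ has a corona decomposition.
\item[\rm(b)] If a Carleson family, with a uniform constant, is chosen in each
tree of a corona decomposition, then the union of these families is Carleson.
\item[\rm(c)] A corona decomposition of $\D$ can be refined so that each cube
from a given Carleson family forms a tree by itself.
\item[\rm(d)] $\partial_K\T$ is Carleson for every tree $\T$, with a constant
depending on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Fix $x_0\in X$ and let $\cS=\{Q:x_0\in\tau^{-1}B_Q\}$. The cubes in $\cS$ of
size $\ell$ lie in $B(x_0,2\ell/\tau)$, so $\cS$ is Carleson by~\eqref{eq-rev}.
Every cube is contained in a cube from $\cS$. Assigning it to the smallest one
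partitions $\D$ into trees with tops in $\cS$.

(b) A subcube of $Q$ belongs either to the tree containing $Q$ or to a tree
with top $T\subset Q$. These trees contribute at most $C\mu(Q)$ and $C\mu(T)$,
respectively.

(c) Add the given cubes and their children to the family of tops.

(d) If $Q_0\in\T$, then the subcubes of $Q_0$ in $\partial_K\T$ belong to the
boundary of the tree $\{Q\in\T:Q\subset Q_0\}$. It therefore suffices to show
that $\sum_{Q\in\partial_K\T}\mu(Q)\le C\mu(T)$. For a cube $W$, let $\E(W)$
consist of those $R\subset W$ for which $\ell(R)\ge\ell(W)/K$ or
$\dist(x_R,X\setminus W)\le K^2\ell(R)$. By~\eqref{eq-small-bdy},
$\sum_{R\in\E(W)}\mu(R)\le C\mu(W)$.

If $Q\in\partial_K\T\setminus\E(T)$, then there is $R\in\N_K(Q)\setminus\T$, and
necessarily $R\subset T$. Thus $R\subset W$ for a maximal subcube $W$ of $T$
not belonging to $\T$. Since $Q\in\T$, either $Q\cap W=\emptyset$ or
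$\ell(Q)>\ell(W)$. In both cases $R\in\E(W)$. Each $R$ arises from boundedly
many $Q$, and the cubes $W$ are disjoint, so the estimate follows.
\end{proof}

We will split trees by stopping and restarting: select a subtree with the same
top, and repeat the selection below each maximal cube that is left over. If in
each selection the maximal left-over cubes cover at most a fixed proportion
$1-c$ of the top, then summing a geometric series shows that the result is a
corona decomposition. It is enough that this happens in one of any two
consecutive selections.

\section{A corona decomposition for Lipschitz maps}

In this section and the next, $f:X\to\R^n$ is $1$-Lipschitz and $0<\de<1$. Given
a linear subspace $P\subset\R^n$, we denote the orthogonal projections onto $P$
and $P^\perp$ by $\pi$ and $\pi^\perp$.

\begin{deff}\label{deff-good}
Let $M\ge1$ and $0<\eta<1$. A tree $\T$ is \emph{$(\de,M,\eta)$-good} if there
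are a subspace $P\subset\R^n$ with an orthonormal basis $e_1,\dots,e_k$,
$0\le k\le n$, and fields $b_1,\dots,b_k$ such that for all $Q\in\T$ and all $i$,
\begin{enumerate}
\item[(a)] $|\pi^\perp(f(x)-f(y))|\le\de\ell(Q)$ for $x,y\in AB_Q$;
\item[(b)] $\|\dvg b_i\|\le\eta/\ell(Q)$;
\item[(c)] $|b_i|_R\le M$ and $|(Df\cdot b_i)_R-e_i|\le\eta$ for every cube $R$
which meets $AB_Q$ and satisfies $\eta\ell(Q)\le\ell(R)\le\ell(Q)$.
\end{enumerate}
\end{deff}

Subtrees of good trees are good. In the following result it is essential that
$M$ does not depend on $\eta$.

\begin{prop}\label{prop-corona}
There is $M$, depending only on $\de$ and the data, such that for each
$0<\eta<1$ there is a corona decomposition of $\D$ in which every tree is a
single cube or is $(\de,M,\eta)$-good. Its Carleson constant depends only on
$\de$, $\eta$ and the data.
\end{prop}

Let $0<a<1$. We call a cube $Q$ \emph{$P$-active} if there is a field $b$ with
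\begin{equation}\label{eq-active}
\fint_Q|b|^q\,d\mu\le1,\quad\|\dvg b\|\le\frac1{\ell(Q)}\quad\text{and}\quad
|\pi^\perp(Df\cdot b)_Q|\ge2a.
\end{equation}

\begin{lem}\label{lem-active}
There is $a$, depending only on $\de$ and the data, such that if condition
\textup{(a)} in Definition~\ref{deff-good} fails for a cube $Q$ and a subspace
$P$, then some cube of size $\ell(Q)$ meeting $2\la AB_Q$ is $P$-active.
\end{lem}

\begin{proof}
Write $\ell=\ell(Q)$. There are $x,y\in AB_Q$ and a unit vector $\xi\in P^\perp$
such that $u=\xi\cdot f$ satisfies $u(x)-u(y)>\de\ell$. Apply
Lemma~\ref{lem-field} with $B=2AB_Q$, $E=B(x,\de\ell/4)$ and $F=B(y,\de\ell/4)$.
Since $u_E-u_F\ge\de\ell/2$, we get
$\fint_{\la B}\xi\cdot(Df\cdot b)\,d\mu\ge\de/4A$. Hence
$\xi\cdot(Df\cdot b)_R\ge c$ for one of the cubes $R$ of size $\ell$ meeting
$\la B$. A small multiple of $b$ then satisfies~\eqref{eq-active} for $R$.
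\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-corona}]
Fix $a$ as in Lemma~\ref{lem-active} and let
\[
L=(2a^{-p})^{1/q},\quad M_0=1,\quad M_{k+1}=L(1+nM_k)/a,\quad M=M_n,
\quad\eps=\eta/M.
\]
A \emph{$k$-frame} on a tree $\T$ consists of orthonormal vectors
$e_1,\dots,e_k$ and fields $b_1,\dots,b_k$ such that for all $Q\in\T$ and all $i$,
\begin{equation}\label{eq-frame}
|b_i|_Q\le M_k,\quad\|\dvg b_i\|\le M_k/\ell(Q)\quad\text{and}\quad
|(Df\cdot b_i)_Q-e_i|\le M_k\eps.
\end{equation}
The frame is \emph{complete} if no cube in $\T$ is $P$-active, where $P$ is the
span of the $e_i$. Every tree has a $0$-frame, and every $n$-frame is complete.

We claim that a tree $\T$ with a $k$-frame has a corona decomposition into trees
each of which has a complete $k$-frame or a $(k+1)$-frame.

We first split $\T$ by stopping and restarting. Let $Q_0\in\T$ be the current
top. If $Q_0$ is not $P$-active, we stop at the maximal $P$-active subcubes of
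$Q_0$. The frame is complete on the selected tree, and all the next tops are
$P$-active.

If $Q_0$ is $P$-active, take $b$ as in~\eqref{eq-active} and let $V=Df\cdot b$.
We stop at the maximal subcubes $R$ of $Q_0$ for which
\[
|\pi^\perp V_R|<a\quad\text{or}\quad\fint_R|b|^q\,d\mu>L^q.
\]
Let $E_1$ and $E_2$ be the unions of all subcubes of $Q_0$ satisfying the first
and the second condition, respectively. Decomposing these sets into maximal
cubes gives $\mu(E_2)\le L^{-q}\mu(Q_0)=\frac12a^p\mu(Q_0)$ and
\[
2a\mu(Q_0)\le\biggl|\int_{Q_0}\pi^\perp V\,d\mu\biggr|
\le a\mu(E_1)+\mu(Q_0\setminus E_1)^{1/p}\mu(Q_0)^{1/q}.
\]
Thus $\mu(Q_0\setminus E_1)\ge a^p\mu(Q_0)$, and the next tops have total
measure at most $(1-\frac12a^p)\mu(Q_0)$. So we have obtained a corona
decomposition of $\T$.

Let $\T'$ be one of its trees with an active top $Q_0$, and let $b$ and $V$ be
as above. For $Q\in\T'$ we have $|V_Q|\le|b|_Q\le L$ and $|\pi^\perp V_Q|\ge a$.
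On each maximal subcube $W$ of $Q_0$ not belonging to $\T'$, replace $V$ by
$V_W$. The resulting function $\widetilde V$ has the same mean values as $V$ on
the cubes in $\T'$. Moreover, $|\widetilde V|\le CL$ a.e.\ in $Q_0$, by doubling
and the Lebesgue differentiation theorem. We split $\T'$ by stopping, below
each top $T$, at the maximal cubes $R\in\T'$ with $|V_R-V_T|>\eps$. Summing
over these $R$, we have
\[
\int_T|\widetilde V-V_T|^2\,d\mu
\ge\sum_R\biggl(\int_R|\widetilde V-V_R|^2\,d\mu+\eps^2\mu(R)\biggr).
\]
By iteration, the measures of all the tops strictly below $T$ add up to at most
$CL^2\eps^{-2}\mu(T)$. Hence this is a corona decomposition of $\T'$. On its
tree with top $T$ we let
\[
e_{k+1}=\frac{\pi^\perp V_T}{|\pi^\perp V_T|}\quad\text{and}\quad
b_{k+1}=\frac{b-\sum_{i=1}^k(V_T\cdot e_i)b_i}{|\pi^\perp V_T|}.
\]
For $Q$ in this tree,
\[
|(Df\cdot b_{k+1})_Q-e_{k+1}|
\le\frac1a\biggl(|V_Q-V_T|+L\sum_{i=1}^k|(Df\cdot b_i)_Q-e_i|\biggr)
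\le M_{k+1}\eps.
\]
The other two bounds in~\eqref{eq-frame} follow from the triangle inequality in
the same way. By Lemma~\ref{lem-trees}\,(b), the claim is proved.

Starting from Lemma~\ref{lem-trees}\,(a) and using the claim $n$ times, we get a
corona decomposition of $\D$ into trees $\T$ with complete frames. Let
$K=2\la A+1+M/\eta$. By Lemma~\ref{lem-trees}, we can refine the decomposition
so that each cube in $\bigcup_\T\partial_K\T$ is a tree by itself. Every other
tree lies in some $\T\setminus\partial_K\T$. For its cubes, condition~(a) in
Definition~\ref{deff-good} follows from Lemma~\ref{lem-active}. Condition~(b)
follows from~\eqref{eq-frame} for the top of $\T$, and~(c) follows
from~\eqref{eq-frame} for the cubes in $\N_K(Q)\subset\T$.
\end{proof}

\section{Proof of Theorem~\ref{thm-Cheeger}}

For a cube $Q$ in a good tree, let $\Delta_Q$ be the ball in $P$ with centre
$\pi f(x_Q)$ and radius $2\ell(Q)$. Then $\Delta_R\subset\Delta_Q$ if
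$R\subset Q$. We fix $t=n+1$. The following estimate does not depend on the
number of generations in the tree.

\begin{prop}\label{prop-key}
For each $M\ge1$ there are $\eta_0>0$ and $C$, depending only on $M$ and the
data, such that if $\T$ is a $(\de,M,\eta)$-good tree with top $T$,
$\eta\le\eta_0$ and $k\ge1$, then for all measurable $g\ge0$ on $P$,
\begin{equation}\label{eq-key}
\int_T\,\sup_{x\in Q\in\T}g_{\Delta_Q}\,d\mu(x)
\le C\mu(T)\biggl(\fint_{\Delta_T}g^t\,dy\biggr)^{1/t}.
\end{equation}
\end{prop}

\begin{proof}
By monotone convergence we can assume that $\T$ is finite. After rescaling $d$,
$f$ and $\mu$, we have $\ell(T)=\mu(T)=1$. Identify $P$ with $\R^k$ using the
basis $e_1,\dots,e_k$, and let $F=\pi f$. The number $0<\ka\le\frac1{10}$ will
be chosen at the end, and $\eta_0=\frac12\tau^2\ka^2$. Until then, constants
depend only on the data. Let
\[
\rho(x)=\ka\min_{Q\in\T}(\ell(Q)+d(x,x_Q))\quad\text{and}\quad
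\A g(x)=\fint_{B(F(x),\rho(x))}|g|\,dy.
\]
Then $\rho$ is $\ka$-Lipschitz and bounded away from zero, and $\rho\le4\ka$ on
$3B_T$. Let $0\le\chi\le1$ be $1$-Lipschitz with $\chi=1$ on $B_T$ and $\chi=0$
outside $2B_T$. Let $\Lambda$ be the least constant such that
\[
\int_X\chi\A g\,d\mu\le\Lambda\|g\|_{L^t}\quad\text{for all }g\in L^t(\R^k).
\]
It is finite, as $\inf\rho>0$. If $x\in Q\in\T$, then
$B(F(x),\rho(x))\subset\Delta_Q\subset\Delta_T$ and so
$g_{\Delta_Q}\le\A(\M(g\one_{\Delta_T}))(x)$. By the maximal theorem, it
therefore suffices to bound $\Lambda$.

\emph{Step 1. Test functions.}
To estimate $\Lambda$, it is enough to consider
$0\le g\in C_0^\infty(B(F(x_T),3))$ with $\|g\|_{L^t}=1$. Let
$v=(v_1,\dots,v_k)$ be the gradient of the Newtonian potential of $g$, with the
sign chosen so that $\dvg v=g$. It is smooth, with bounded derivatives.
H\"older's inequality (recall that $t>k$) and the Calder\'on--Zygmund inequality
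give
\[
\|v\|_{L^\infty}+\|\nabla v\|_{L^t}\le C.
\]
Fix $0\le\psi\in C_0^\infty(B(0,2))$ with integral $1$ which is positive on the
closed unit ball of $\R^k$. For $x\in X$, let
\[
u_i(x)=\int v_i(F(x)+\rho(x)z)\psi(z)\,dz,\quad
G_i(x)=\int\nabla v_i(F(x)+\rho(x)z)\psi(z)\,dz.
\]
Since $\dvg v=g\ge0$, we have
\begin{equation}\label{eq-trace}
\A g\le C\sum_{i=1}^kG_i\cdot e_i.
\end{equation}
The functions $u_i$ are Lipschitz and $|u_i|\le C$. By the chain rule,
\begin{equation}\label{eq-chain-rule}
Du_i\cdot b_i=G_i\cdot(Df\cdot b_i)
+(D\rho\cdot b_i)\int z\cdot\nabla v_i(F+\rho z)\psi(z)\,dz.
\end{equation}
Definition~\ref{deff-good}\,(c) with $Q=T$ gives $\int_{3B_T}|b_i|\,d\mu\le CM$.
Testing the divergence bound with $\chi u_i$ thus yields
\begin{equation}\label{eq-test}
\biggl|\int_X\chi\,Du_i\cdot b_i\,d\mu\biggr|
\le\int_X|u_i|\,|D\chi|\,|b_i|\,d\mu+\eta\int_X\chi|u_i|\,d\mu\le CM.
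\end{equation}

\emph{Step 2. Whitney cubes.}
Write $\rho_R=\rho(x_R)$. Among the cubes of size at most $1$ meeting $2B_T$,
let $\mathcal W$ consist of the maximal ones with $\ell(R)\le\ka\rho_R$. This
is a finite disjoint family covering almost all of $2B_T$, and it contains no
cube of size $1$. Considering the parent of $R\in\mathcal W$ shows that
\[
\tfrac12\tau\ka\rho_R\le\ell(R)\le\ka\rho_R.
\]
Let $d_R=\rho_R/\ka\le4$ and choose $Q_0\in\T$ with
$d_R=\ell(Q_0)+d(x_R,x_{Q_0})$. Let $Q\in\T$ be the smallest cube containing
$Q_0$ with $\ell(Q)\ge d_R/4$. Then $\ell(Q)\le d_R/\tau$ and
$d(x_R,x_Q)\le5\ell(Q)$. Hence $R$ meets $AB_Q$ and
$\eta_0\ell(Q)\le\ell(R)\le\ell(Q)$, so Definition~\ref{deff-good}\,(c) gives
\begin{equation}\label{eq-on-R}
|b_i|_R\le M\quad\text{and}\quad|(Df\cdot b_i)_R-e_i|\le\eta\le\ka.
\end{equation}

\emph{Step 3. Absorption.}
For $R\in\mathcal W$, let $m_R=\inf_R\chi$ and
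\[
H_R=\fint_{B(F(x_R),3\rho_R)}|\nabla v|\,dy.
\]
Let $x\in R$. Both $|F(x)-F(x_R)|$ and $|\rho(x)-\rho_R|$ are at most
$\ka\rho_R$. Thus the kernel $y\mapsto\rho(x)^{-k}\psi((y-F(x))/\rho(x))$ is
supported in $B(F(x_R),3\rho_R)$, and it differs from the kernel at $x_R$ by at
most $C\ka\rho_R^{-k}$. It follows that on $R$,
\[
|G_i|\le CH_R\quad\text{and}\quad
|\chi G_i-m_RG_i(x_R)|\le C(\ka m_R+\ell(R))H_R,
\]
and that the last term in~\eqref{eq-chain-rule} is at most $C\ka|b_i|H_R$ in
absolute value. Replacing $\chi G_i$ by the constant $m_RG_i(x_R)$ and
using~\eqref{eq-on-R}, we obtain
\begin{equation}\label{eq-error}
\biggl|\int_R\chi(Du_i\cdot b_i-G_i\cdot e_i)\,d\mu\biggr|
\le CM(\ka m_R+\ell(R))H_R\,\mu(R).
\end{equation}
By H\"older's inequality, $\ell(R)H_R\le C\rho_R^{1-k/t}\le C$. Moreover,
$m_RH_R\le\chi\A(\M|\nabla v|)$ on $R$. Summing~\eqref{eq-error} over $R$ and
$i$, and using~\eqref{eq-trace} and~\eqref{eq-test}, we arrive at
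\[
\int_X\chi\A g\,d\mu\le CM+CM\ka\int_X\chi\A(\M|\nabla v|)\,d\mu
\le C_1M(1+\ka\Lambda),
\]
where $C_1\ge5$ depends only on the data. Thus $\Lambda\le C_1M(1+\ka\Lambda)$,
and the choice $\ka=1/(2C_1M)$ gives $\Lambda\le2C_1M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Cheeger}]
Almost all of $B$ is covered by boundedly many cubes $Q_0$ with
$\tau r<\ell(Q_0)\le r$, so we can assume that $E\subset Q_0$. Take the
decomposition from Proposition~\ref{prop-corona} with $\eta=\eta_0$, and add
$Q_0$ to the tops. Let $\G_0=\{Q_0\}$, and let $\G_{j+1}$ consist of the maximal
tops which meet $E$ and lie strictly below a cube from $\G_j$.

If $T\in\G_j$ is the top of a good tree, then $P=\R^n$, by
Definition~\ref{deff-good}\,(a) and the assumption on $E$. For trees consisting
of one cube we also take $P=\R^n$, and then~\eqref{eq-key} is H\"older's
inequality. So~\eqref{eq-key} holds with $P=\R^n$ for the tree of every
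$T\in\G_j$. For $g\ge0$ on $\R^n$, let
\[
S_j(g)=\sum_{T\in\G_j}\mu(T)\,g_{\Delta_T}.
\]
The cubes $R\in\G_{j+1}$ below $T\in\G_j$ are disjoint, the parent $Q$ of each
belongs to the tree of $T$, and $g_{\Delta_R}\le Cg_{\Delta_Q}$.
Hence~\eqref{eq-key} shows that $S_{j+1}(g)\le CS_j(\M_tg)$.

Let $Z\supset f(E)$ be open and let $z=|Z|/r^n$. Let $E_j$ be the part of $E$
covered by $\G_j$ but not by $\G_{j+1}$. Almost every $x\in E_j\cap T$,
$T\in\G_j$, lies in arbitrarily small cubes $Q$ from the tree of $T$, and
$\Delta_Q\subset Z$ when $Q$ is small. By~\eqref{eq-key} and the boundedness of
$\M_t$ on $L^{2t}(\R^n)$,
\[
\mu(E_j)\le CS_j(\M_t\one_Z)\le C^{j+1}S_0(\M_t^{j+1}\one_Z)
\le C_2^{j+1}z^{1/2t}\mu(Q_0),
\]
where $C_2\ge2$. On the other hand, the Carleson condition shows that the cubes
from $\G_{j+m}$ below $T\in\G_j$ have total measure at most $C\mu(T)/m$, since
this total measure is nonincreasing in $m$. Hence
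$\sum_{T\in\G_j}\mu(T)\le C2^{-cj}\mu(Q_0)$. Altogether,
\[
\mu(E)\le C(C_2^jz^{1/2t}+2^{-cj})\mu(Q_0)\quad\text{for all }j\ge0.
\]
If $z<1$, we choose the largest $j$ with $C_2^j\le z^{-1/4t}$ and get
$\mu(E)\le Cz^\theta\mu(B)$. For $z\ge1$ this is trivial. Taking the infimum
over $Z$ completes the proof.
\end{proof}

\section{Flat trees and the proof of Theorem~\ref{thm-UR}}

In this section and the next, $X\subset\R^n$ is closed and $f$ is the inclusion
map. The balls $B_Q$ are still balls in $X$. Let $\de_0=\min\{c_0/4,\tau\}$.

\begin{thm}\label{thm-flat}
Let $0<\de\le\de_0$. Then $\D$ has a corona decomposition in which every tree
$\T$ is a single cube or is \emph{flat} in the following sense. There are a
subspace $P$ of dimension $k\ge1$ and a number $\Theta>0$ such that for all
$Q\in\T$,
\begin{enumerate}
\item[\rm(a)] $|\pi^\perp(x-y)|\le\de\ell(Q)$ for $x,y\in AB_Q$\textup{;}
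\item[\rm(b)] $\dist(z,X)<\de\ell(Q)$ for $z\in x_Q+P$ with
$|z-x_Q|\le(A-1)\ell(Q)$\textup{;}
\item[\rm(c)] $C^{-1}\Theta\ell(Q)^k\le\mu(Q)\le C\Theta\ell(Q)^k$.
\end{enumerate}
Here $C$ and the Carleson constant depend only on $\de$ and the data.
\end{thm}

We first record that in any tree $\T$ with top $T$ satisfying~(a),
\begin{equation}\label{eq-cone}
|x-x_R|\le2|\pi(x-x_R)|+2\de\ell(R)\quad\text{for }R\in\T\text{ and }x\in AB_T.
\end{equation}
Indeed, let $Q\in\T$ be the smallest cube containing $R$ with $x\in AB_Q$.
Either $Q=R$, or $|x-x_R|\ge(A-1)\tau\ell(Q)\ge\ell(Q)$. So~(a) gives
$|\pi^\perp(x-x_R)|\le\de\ell(R)+\de|x-x_R|$, and~\eqref{eq-cone} follows.

\begin{proof}
Apply Proposition~\ref{prop-corona} with a small $\eta\le\eta_0$, and let $\T$
be a good tree. Then~(a) holds. Since $X$ is connected and $\ell(Q)\le\diam X$,
there is $x\in X$ with $|x-x_Q|=\ell(Q)/3$, and hence $k\ge1$.

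To prove~(b), let $Q\in\T$ and $\ell=\ell(Q)$. Fix a smooth function
$0\le\varphi\le1$ on $\R^n$, compactly supported in the open unit ball, with
$\varphi(x)=1$ for $|x|\le\frac12$. For $z$ as in~(b), let
\[
\varphi_z(x)=\varphi\Bigl(\frac{x-z}{\de\ell}\Bigr)\quad\text{and}\quad
m(z)=\int_X\varphi_z\,d\mu.
\]
Then $m(x_Q)\ge c\mu(Q)$, and by the chain rule,
\[
\partial_{e_i}m(z)=\int_X\nabla\varphi_z\cdot(Df\cdot b_i-e_i)\,d\mu
-\int_XD\varphi_z\cdot b_i\,d\mu.
\]
The last integral is at most $C\eta\mu(Q)/\ell$ in absolute value, by
Definition~\ref{deff-good}\,(b). We split the first integral over the cubes $R$
meeting $AB_Q$ with $\eta\ell\le\ell(R)<\eta\ell/\tau$. By
Definition~\ref{deff-good}\,(c), each of them contributes at most
\[
(\eta\|\nabla\varphi_z\|_\infty+2M\ell(R)\|\nabla^2\varphi_z\|_\infty)\mu(R)
\le C\eta\mu(R)/\ell.
\]
Thus $m(z)\ge(c-C\eta)\mu(Q)$, where $c$ and $C$ depend on $\de$ but not on
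$\eta$. We fix $\eta$ so small that $m(z)>0$, which gives~(b).

To obtain~(c), we split $\T$ further. Let $\Theta(Q)=\mu(Q)/\ell(Q)^k$ and let
$\Gamma>1$. Below a top $T\in\T$, we stop at the maximal cubes $R\in\T$ for
which $\Theta(R)<\Theta(T)/\Gamma$ or $\Theta(R)>\Gamma\Theta(T)$. We call them
light and heavy, respectively.

If $R,R'\in\T$ are disjoint and $\ell(R)\le\ell(R')$, then
$|x_R-x_{R'}|\ge c_0\ell(R')$, and~\eqref{eq-cone} gives
$|\pi(x_R-x_{R'})|\ge c_0\ell(R')/4$. The balls in $P$ with centres $\pi x_R$
and radii $c_0\ell(R)/8$, where $R$ runs over the stopping cubes, are therefore
disjoint subsets of $\Delta_T$. Hence
\[
\sum_{R\text{ light}}\mu(R)
\le\frac{\Theta(T)}{\Gamma}\sum_{R\text{ light}}\ell(R)^k
\le\frac{C\mu(T)}{\Gamma}.
\]
Next, let $Z$ be the union of the balls $\Delta_R$ with $R$ heavy. Then
\[
|Z|\le\frac{C}{\Gamma\Theta(T)}\sum_{R\text{ heavy}}\mu(R)
\le\frac{C\ell(T)^k}{\Gamma}.
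\]
Proposition~\ref{prop-key}, applied to $g=\one_Z$ and the good tree
$\{Q\in\T:Q\subset T\}$, yields
\[
\sum_{R\text{ heavy}}\mu(R)\le C\Gamma^{-1/t}\mu(T).
\]
For large $\Gamma$, the stopping cubes thus have total measure at most
$\frac12\mu(T)$. We obtain a corona decomposition of $\T$ whose trees
satisfy~(c) with $\Theta=\Theta(T)$, and Lemma~\ref{lem-trees}\,(b) finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-UR}]
Let $\de$ be small. Since $\D$ is not Carleson, there are flat trees. Let $Q$
belong to one of them and let $\ell=\ell(Q)$. A maximal $4\de\ell$-separated
subset of $\{z\in x_Q+P:|z-x_Q|\le\ell\}$ has cardinality comparable to
$\de^{-k}$. The Euclidean balls of radius $2\de\ell$ about its points are
disjoint, and each has measure at least $c(\de\ell)^d$, by
Theorem~\ref{thm-flat}\,(b) and Ahlfors regularity. The concentric balls of
radius $6\de\ell$ cover $B_Q$, by~(a). Hence $c\le\de^{d-k}\le C$, with $c$ and
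$C$ independent of $\de$. For small $\de$ this forces $k=d$.

Consequently, for every small $\de$, the cubes $Q$ for which $X$ is not
bilaterally within distance $\de\ell(Q)$ of a $d$-plane in the Euclidean ball
with centre $x_Q$ and radius $2\ell(Q)$ form a Carleson family. This is the
bilateral weak geometric lemma. By David--Semmes~\cite[Theorem~I.2.4]{DS}, it
implies uniform rectifiability when $d<n$. The case $d=n$ is trivial.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}

Fix the decomposition from Theorem~\ref{thm-flat} with $\de=\de_0$. Let $K$ be a
large constant, depending only on $\tau$, and let
\[
\cS=\bigcup_\T\partial_K\T\quad\text{and}\quad
\osc_Ru=\sum_{W\in\N_K(R)}|u_W-u_R|.
\]
The family $\cS$ is Carleson, by Lemma~\ref{lem-trees}. We say that $Q'$ is
\emph{adjacent} to $Q$ if $\ell(Q')\in\{\ell(Q),\tau\ell(Q)\}$ and
$|x_{Q'}-x_Q|\le6\ell(Q)/\tau$.

The next result is a $1$-Poincar\'e inequality with an error term. The point is
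that the family $\cS$ carrying the error is the same for all functions.

\begin{prop}\label{prop-sparse}
If $u$ is Lipschitz and $Q'$ is adjacent to $Q$, then
\[
\frac{\mu(Q)}{\ell(Q)}|u_{Q'}-u_Q|\le C\int_{CB_Q}\Lip u\,d\mu
+C\sum_{\substack{R\in\cS,\ R\subset CB_Q\\ \ell(R)\le\ell(Q)}}
\frac{\mu(R)}{\ell(R)}\osc_Ru.
\]
\end{prop}

\begin{proof}
This is trivial if $Q\in\cS$, so assume that $Q$ belongs to a flat tree $\T$
with top $T$. Let $\alpha=7/\tau$ and
$\Omega=\{y\in P:|y-\pi x_Q|\le\alpha\ell(Q)\}$. Let $\eps\le\ell(Q)$ be the
size of some generation. For $y\in\Omega$, let $R(y)$ be a cube of smallest
size among those $R\in\T$ which satisfy
\[
\ell(R)\ge\eps\quad\text{and}\quad|y-\pi x_R|\le\alpha\ell(R),
\]
ties being broken by a fixed enumeration. Put
\[
\rho(y)=\ell(R(y)),\quad U(y)=u_{R(y)}\quad\text{and}\quad
G(y)=\frac{\osc_{R(y)}u}{\rho(y)}.
\]
Then $\eps\le\rho\le\ell(Q)$, and $R(y)\subset CB_Q$ by~\eqref{eq-cone}.

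\emph{Step 1. Properties of the cubes $R(y)$.}
We have
\begin{equation}\label{eq-rho}
\rho(y')\le\tau^{-1}\max\{\rho(y),|y-y'|\}\quad\text{for }y,y'\in\Omega.
\end{equation}
To see this, denote the maximum by $m$. We can assume that $m<\ell(Q)$. The
smallest cube $R\supset R(y)$ with $\ell(R)>m$ then belongs to $\T$, has size
at most $m/\tau$, and satisfies
\[
|y'-\pi x_R|\le m+\alpha\rho(y)+\ell(R)\le(2+\alpha\tau)\ell(R)\le\alpha\ell(R).
\]
This proves~\eqref{eq-rho}. In particular,
$\tau\rho(y)\le\rho(y')\le\rho(y)/\tau$ if $|y-y'|\le\frac12\tau\rho(y)$.

Next, let $W$ be a cube with $x_W\in AB_T$. By~\eqref{eq-cone},
\begin{equation}\label{eq-neighbour}
W\in\N_K(R(y))\quad\text{if}\quad
\frac{\rho(y)}{C_\tau}\le\ell(W)\le C_\tau\rho(y)
\text{ and }|y-\pi x_W|\le C_\tau\rho(y),
\end{equation}
where $C_\tau=10\tau^{-3}$ and we now fix $K=2C_\tau+2\alpha+1$.

Finally, $R=R(y)$ belongs to $\cS$ unless $\ell(R)=\eps$. Indeed,
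Theorem~\ref{thm-flat}\,(b) provides $x\in X$ at distance less than
$\de\ell(R)$ from $x_R+y-\pi x_R$. As the union of each generation is dense, we
can take $x$ in a cube $W$ of size $\tau\ell(R)$. Then $W\in\N_K(R)$ and
$|y-\pi x_W|\le\de\ell(R)+\ell(W)\le2\ell(W)$. If $\ell(R)>\eps$, the minimality
of $R$ shows that $W\notin\T$, and so $R\in\partial_K\T$.

\emph{Step 2. A Poincar\'e inequality on $\Omega$.}
If $y,y',y''\in\Omega$ are within distance $\frac12\tau\rho(z)$ of $z\in\Omega$,
then $R(y),R(y')\in\N_K(R(y''))$ by~\eqref{eq-neighbour}, and so
$|U(y)-U(y')|\le2\rho(y'')G(y'')$. Given $y_0,y_1\in\Omega$, walk along the
segment $[y_0,y_1]$, taking from each point $z$ a step of length
$\frac12\tau\rho(z)$. Averaging over $y''$ in each full step, and taking
$y''=y_1$ in the last step, which may be shorter, we get
\[
|U(y_0)-U(y_1)|\le C\int_{[y_0,y_1]}G\,ds+2\ell(Q)G(y_1).
\]
Integrating over $y_0$ and $y_1$, as in the usual proof of the Poincar\'e
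inequality on a Euclidean ball, gives
\begin{equation}\label{eq-PI-plane}
\int_\Omega|U-U_\Omega|\,dy\le C\ell(Q)\int_\Omega G\,dy.
\end{equation}

\emph{Step 3. Back to $X$.}
All subcubes $W$ of $Q'$ satisfy $|x_W-x_Q|\le(\alpha-1)\ell(Q)$. Consider the
maximal ones with $\ell(W)\le\rho(\pi x_W)$. They form a finite partition of
$Q'$ up to a null set. They also satisfy $\rho(\pi x_W)\le\tau^{-2}\ell(W)$.
This is clear if $W=Q'$, and otherwise follows from~\eqref{eq-rho} by
considering the parent of $W$.

Let $\Omega_W\subset\Omega$ be the ball in $P$ with centre $\pi x_W$ and radius
$\frac12\tau\ell(W)$. For $y\in\Omega_W$ we have $W\in\N_K(R(y))$,
by~\eqref{eq-neighbour}. It follows that the balls $\Omega_W$ have bounded
overlap and that $|u_W-U(y)|\le\ell(Q)G(y)$ on $\Omega_W$. Moreover,
$\mu(W)\le C\Theta|\Omega_W|$ by Theorem~\ref{thm-flat}\,(c) for $R(y)$.
Together with~\eqref{eq-PI-plane}, this yields
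\begin{align*}
\mu(Q')|u_{Q'}-U_\Omega|&\le\sum_W\mu(W)|u_W-U_\Omega|\\
&\le C\Theta\int_\Omega(|U-U_\Omega|+\ell(Q)G)\,dy
\le C\Theta\ell(Q)\int_\Omega G\,dy.
\end{align*}
The same holds with $Q$ in place of $Q'$. Since
$\Theta|\{y:R(y)=R\}|\le C\Theta\ell(R)^k\le C\mu(R)$, we conclude that
\[
\frac{\mu(Q)}{\ell(Q)}|u_{Q'}-u_Q|
\le C\sum_{R\in\{R(y):y\in\Omega\}}\frac{\mu(R)}{\ell(R)}\osc_Ru.
\]
By Step~1, the cubes in this sum which are not in $\cS$ have size $\eps$. They
are disjoint and contribute at most
\[
C\int_{CB_Q}\,\sup_{x'\in B(x,C\eps)}\frac{|u(x')-u(x)|}{\eps}\,d\mu(x).
\]
The integrand is bounded uniformly in $\eps$, and its upper limit as $\eps\to0$
is at most $C\Lip u(x)$. The reverse Fatou lemma completes the proof.
\end{proof}

We now linearize the error term. Let $1<s<p$ be the Keith--Zhong exponent from
Section~\ref{sect-metric}, so that $s'=s/(s-1)>q$. For $R\in\cS$, apply
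Lemma~\ref{lem-field}, with $s$ in place of $p$, to each pair $R,W$ with
$W\in\N_K(R)$. The sum $\vartheta_R$ of the absolute values of these fields
vanishes outside $CB_R$ and satisfies
\begin{equation}\label{eq-theta}
\int_X\vartheta_R^{s'}\,d\mu\le C\mu(R)\quad\text{and}\quad
\frac{\mu(R)}{\ell(R)}\osc_Ru\le C\int_X\vartheta_R\Lip u\,d\mu
\end{equation}
for all Lipschitz $u$. Define
\[
Hg=\sum_{R\in\cS}|g|_R\,\vartheta_R.
\]

\begin{lem}\label{lem-RdF}
There is a function $h$ such that $0<h<\infty$ and $Hh+\M_qh\le Ch$ a.e.
\end{lem}

\begin{proof}
Fix $q<\beta<s'$. We bound $H$ on $L^\beta(\mu)$ by the usual argument for
sparse operators. Applying the Carleson condition to the cubes contained in the
superlevel sets of a function $\Phi\ge0$ shows that
$\sum_{R\in\cS}\mu(R)\inf_R\Phi\le C\int_X\Phi\,d\mu$. For $\varphi\ge0$,
H\"older's inequality and~\eqref{eq-theta} thus give
\begin{align*}
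\int_X\varphi Hg\,d\mu
&\le C\sum_{R\in\cS}\mu(R)|g|_R\biggl(\fint_{CB_R}\varphi^s\,d\mu\biggr)^{1/s}\\
&\le C\int_X\M g\,\M_s\varphi\,d\mu
\le C\|g\|_{L^\beta}\|\varphi\|_{L^{\beta'}},
\end{align*}
because $\beta'=\beta/(\beta-1)>s$. As $\beta>q$, the sublinear operator
$S=H+\M_q$ is bounded on $L^\beta(\mu)$, say with norm at most $C_3$. Let $g_0$
be the characteristic function of a ball and
\[
h=\sum_{j=0}^\infty(2C_3)^{-j}S^jg_0\in L^\beta(\mu).
\]
Then $h>0$ since $\M_qg_0>0$, and $Sh\le2C_3h$ by countable subadditivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
(i) $\Rightarrow$ (iii)
Let $h$ be as in Lemma~\ref{lem-RdF}, $d\nu=h\,d\mu$ and $v=h^{q-1}$. Then
$d\mu=v^{1-p}\,d\nu$. For every ball $B$,
\begin{equation}\label{eq-A1}
h_B\le\biggl(\fint_Bh^q\,d\mu\biggr)^{1/q}\le C\essinf_Bh.
\end{equation}
Hence $\nu(2B)\le C\mu(2B)\essinf_Bh\le C\nu(B)$, and
\[
\fint_Bv\,d\nu=\frac{(h^q)_B}{h_B}\le C\essinf_Bv.
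\]
So $\nu$ is doubling and $v\in A_1(\nu)$.

It remains to prove the $1$-Poincar\'e inequality for $\nu$. Mean values $u_Q$
are still taken with respect to $\mu$. By~\eqref{eq-A1}, $h_Q\le Ch$ a.e.\ in
$CB_Q$, and thus $h_Q\le Ch_R$ for all cubes $R\subset CB_Q$. Multiplying the
inequality in Proposition~\ref{prop-sparse} by $h_Q$ and
using~\eqref{eq-theta}, we get for $Q'$ adjacent to $Q$,
\begin{equation}\label{eq-adjacent}
\frac{\nu(Q)}{\ell(Q)}|u_{Q'}-u_Q|\le C\int_{CB_Q}(h+Hh)\Lip u\,d\mu
\le C\int_{CB_Q}\Lip u\,d\nu.
\end{equation}
For a.e.\ $x\in Q$, the mean values of $u$ over the cubes containing $x$ tend to
$u(x)$. The balls $CB_R$ have bounded overlap within each generation. Therefore
\begin{align*}
\int_Q|u-u_Q|\,d\nu
&\le\sum_{R\subset Q}\ \sum_{R'\text{ child of }R}\nu(R')|u_{R'}-u_R|\\
&\le C\sum_{j=0}^\infty\tau^j\ell(Q)\int_{CB_Q}\Lip u\,d\nu
\le C\ell(Q)\int_{CB_Q}\Lip u\,d\nu.
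\end{align*}
Now let $B$ be a ball of radius $r$, where we can assume that $r\le2\diam X$.
The cubes $Q_1,\dots,Q_m$ meeting $B$ with
$\frac12\tau r<\ell(Q_i)\le\frac12r$ are adjacent to each other, and $m\le C$.
The last estimate and~\eqref{eq-adjacent} give
\[
\int_B|u-u_{Q_1}|\,d\nu\le Cr\int_{CB}\Lip u\,d\nu.
\]
Replacing $u_{Q_1}$ by $\fint_Bu\,d\nu$ costs at most a factor $2$. Thus $\nu$
is $1$-admissible.

(iii) $\Rightarrow$ (ii)
If $v\in A_1(\nu)$, then $\fint_Bv^{1-p}\,d\nu\le C(\fint_Bv\,d\nu)^{1-p}$, which
is the $A_p(\nu)$ condition for $v^{1-p}$.

(ii) $\Rightarrow$ (i)
This is known from Bj\"orn~\cite[Theorem~4]{JB}, and we recall the argument.
H\"older's inequality and the $A_p$ condition give
$\fint_Bg\,d\nu\le C(\fint_Bg^p\,d\mu)^{1/p}$ for $g\ge0$. Taking
$g=\one_{B/2}$ shows that $\mu$ is doubling. If $B$ has radius $r$ and $x\in B$,
then telescoping over the balls $B(x,2^{1-j}r)$ yields
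\[
\biggl|u(x)-\fint_Bu\,d\nu\biggr|\le Cr\sum_{j=0}^\infty2^{-j}
\biggl(\fint_{B(x,2^{1-j}\la r)}(\Lip u)^p\,d\mu\biggr)^{1/p}.
\]
Averaging over $x\in B$ with respect to $\mu$, and using H\"older's inequality,
Fubini's theorem and doubling, we obtain the $p$-Poincar\'e inequality with
dilation $3\la$.
\end{proof}

\section{Consequences of Theorem~\ref{thm-main}}

Corollary~\ref{cor-plane} follows from Theorem~\ref{thm-main} and the next
proposition. The chain condition is modelled on the strong $A_\infty$ condition
of David--Semmes~\cite{DSstrong}, who used that condition to prove weighted
isoperimetric inequalities.

\begin{prop}
A doubling measure $\nu$ on $\R^2$ is $1$-admissible if and only if it satisfies
the chain condition~\eqref{eq-chain}.
\end{prop}

\begin{proof}
Let $\nu$ be $1$-admissible. By doubling, we can assume that $\eps<r/10$. Let
$x_0=0$ and $a=r/2$. The polygon through $x_0,\dots,x_m$ leaves the square
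$[-a,a]^2$. After a rotation, it contains a path
$\gamma\subset[0,a]\times[-a,a]$ joining the vertical sides of
$\Sigma=(0,a)\times(-2a,2a)$. This path separates
$\Sigma_+=(0,a)\times(\frac32a,2a)$ from $\Sigma_-=(0,a)\times(-2a,-\frac32a)$ in
$\Sigma$. Let $u=\min\{1,\dist(\cdot,\gamma)/\eps\}$ on the component of
$\Sigma\setminus\gamma$ containing $\Sigma_+$, and $u=0$ in the rest of
$\Sigma$. Then $u$ is $1/\eps$-Lipschitz, $u=1$ on $\Sigma_+$, $u=0$ on
$\Sigma_-$, and $\Lip u=0$ outside $\bigcup_jB(x_j,2\eps)$. The rectangle
$\Sigma$ is a ball for a fixed norm on $\R^2$. In geodesic spaces the
Poincar\'e inequality holds with $\la=1$, see \cite[Corollary~4.40]{BB}.
Applying it to $u$ on $\Sigma$, and using doubling, gives~\eqref{eq-chain}.

Conversely, assume~\eqref{eq-chain}. Let
$w_\eps(x)=\nu(B(x,\eps))/|B(x,\eps)|$ and $d\nu_\eps=w_\eps\,dx$. For every
smooth compact curve $\gamma$ of diameter $d>0$ and every $x\in\gamma$,
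\begin{equation}\label{eq-curve}
\nu_\eps(B(x,2d))\le Cd\int_\gamma w_\eps\,ds.
\end{equation}
If $d\le2\eps$, this holds because $w_\eps$ is comparable to a constant on
$B(x,2d)$. Otherwise $\nu_\eps(B(x,2d))\le\nu(B(x,3d))$, and we
apply~\eqref{eq-chain} to a chain along $\gamma$ which joins two points at
distance $d$ in steps of arc length between $\eps/2$ and $\eps$.

Let $u\in C^\infty(\R^2)$, let $B$ be a disc of radius $r$, and let $t$ be a
regular value of both $u$ and $u|_{\partial B}$. Then $\{u=t\}\cap\overline B$
consists of finitely many disjoint curves $\gamma_i$, each a Jordan curve or an
arc with endpoints on $\partial B$. Let $x_i\in\gamma_i$ and
$B_i=B(x_i,2\diam\gamma_i)$. Removing a closed disc from $B$ leaves a connected
set, so no $\gamma_i$ separates two points of $B\setminus\bigcup_jB_j$ in $B$.
A transversal path in $B$ between two such points thus crosses each $\gamma_i$
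an even number of times. Hence $u-t$ has constant sign on
$B\setminus\bigcup_jB_j$, and by~\eqref{eq-curve},
\[
\min\{\nu_\eps(B\cap\{u>t\}),\nu_\eps(B\cap\{u<t\})\}
\le\sum_i\nu_\eps(B_i)\le Cr\int_{B\cap\{u=t\}}w_\eps\,ds.
\]
Sard's theorem and the coarea formula now give
$\int_B|u-c_\eps|\,d\nu_\eps\le Cr\int_B|\nabla u|\,d\nu_\eps$, where $c_\eps$ is
a median of $u$ on $B$ with respect to $\nu_\eps$. As $\nu_\eps\to\nu$ weakly,
\[
\inf_{c\in\R}\int_B|u-c|\,d\nu\le Cr\int_{2B}|\nabla u|\,d\nu.
\]
If $u$ is only Lipschitz, then its mollifications $u_j$ converge uniformly, have
uniformly bounded gradients and satisfy
$\limsup_j|\nabla u_j|\le C\Lip u$ everywhere. The reverse Fatou lemma then
gives the $1$-Poincar\'e inequality.
\end{proof}

We finish with three examples on the scope of Theorem~\ref{thm-main}.

\begin{example}
Mackay--Tyson--Wildrick~\cite{MTW} studied the Sierpi\'nski carpets
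$S_{\mathbf a}\subset\R^2$ obtained by removing central squares of relative
side length $a_j$ in the $j$th step. If
$\mathbf a\in\ell^2\setminus\ell^1$, then Lebesgue measure on $S_{\mathbf a}$ is
$p$-admissible for all $p>1$ but not for $p=1$. By Theorem~\ref{thm-main} and
its proof, for each $q<\infty$ there is a weight $h\in L^q(S_{\mathbf a})$,
bounded away from zero, such that $h\,dx$ is $1$-admissible on $S_{\mathbf a}$.
\end{example}

\begin{example}\label{ex-depends}
Let $n\ge2$ and $p>1$. The measure $d\mu=|x|^\alpha\,dx$ is $p$-admissible on
$\R^n$ for all $\alpha>-n$, see \cite[Corollary~15.35]{HKM}. If $d\mu=w\,d\nu$
with $w\in A_p(\nu)$, then $\nu(B(0,r))\le Cr^{(n+\alpha)/p}$ for $r\le1$. No
doubling measure satisfies this for all $\alpha$. Thus $\nu$ cannot be chosen
independently of $\mu$, in contrast to the situation on $\R$.
\end{example}

\begin{example}\label{ex-Schioppa}
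For each $p_0>1$, Schioppa~\cite{Schioppa} constructed a complete doubling space
$(X,\mu)$ such that $X$ and all its tangent spaces support a $p$-Poincar\'e
inequality precisely when $p>p_0$. Suppose that $d\nu=h\,d\mu$ is
$1$-admissible. At a Lebesgue point of $h$ with $0<h<\infty$, the spaces
$(X,\mu)$ and $(X,\nu)$ have the same normalized tangents. These tangents
support a $1$-Poincar\'e inequality, by the stability theorem in
Keith~\cite[Theorem~3]{Keith}, which is a contradiction. So the assumption
$X\subset\R^n$ cannot be dropped from Theorem~\ref{thm-main}.
\end{example}

\begin{thebibliography}{99}
\small

\bibitem{ADHRS} {\sc Arroyo-Rabasa, A., De Philippis, G., Hirsch, J.,
Rindler, F.} and {\sc Skorobogatova, A.}, Higher integrability for measures
satisfying a PDE constraint, arXiv:2106.03077.

\bibitem{Azzam} {\sc Azzam, J.}, Poincar\'e inequalities and uniform
rectifiability, {\it Rev. Mat. Iberoam.} {\bf 37} (2021), 2161--2190.

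\bibitem{Bate} {\sc Bate, D.}, Structure of measures in Lipschitz
differentiability spaces, {\it J. Amer. Math. Soc.} {\bf 28} (2015), 421--482.

\bibitem{BO} {\sc Bate, D.} and {\sc Orponen, T.}, Quantitative absolute
continuity of planar measures with two independent Alberti representations,
{\it Calc. Var. Partial Differential Equations} {\bf 59} (2020), Paper 72.

\bibitem{BB} {\sc Bj\"orn, A.} and {\sc Bj\"orn, J.}, {\it Nonlinear Potential
Theory on Metric Spaces}, European Math. Soc., Z\"urich, 2011.

\bibitem{BBS} {\sc Bj\"orn, A., Bj\"orn, J.} and {\sc Shanmugalingam, N.},
Locally $p$-admissible measures on $\R$, arXiv:1807.02174.

\bibitem{JB} {\sc Bj\"orn, J.}, Poincar\'e inequalities for powers and products
of admissible weights, {\it Ann. Acad. Sci. Fenn. Math.} {\bf 26} (2001),
175--188.

\bibitem{BBK} {\sc Bj\"orn, J., Buckley, S.} and {\sc Keith, S.}, Admissible
measures in one dimension, {\it Proc. Amer. Math. Soc.} {\bf 134} (2006),
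703--705.

\bibitem{Cheeger} {\sc Cheeger, J.}, Differentiability of Lipschitz functions on
metric measure spaces, {\it Geom. Funct. Anal.} {\bf 9} (1999), 428--517.

\bibitem{Christ} {\sc Christ, M.}, A $T(b)$ theorem with remarks on analytic
capacity and the Cauchy integral, {\it Colloq. Math.} {\bf 60/61} (1990),
601--628.

\bibitem{DSstrong} {\sc David, G.} and {\sc Semmes, S.}, Strong $A_\infty$
weights, Sobolev inequalities and quasiconformal mappings, in {\it Analysis and
Partial Differential Equations}, pp.~101--111, Dekker, New York, 1990.

\bibitem{DS} {\sc David, G.} and {\sc Semmes, S.}, {\it Analysis of and on
Uniformly Rectifiable Sets}, Amer. Math. Soc., Providence, RI, 1993.

\bibitem{DMR} {\sc De Philippis, G., Marchese, A.} and {\sc Rindler, F.}, On a
conjecture of Cheeger, in {\it Measure Theory in Non-Smooth Spaces},
pp.~145--155, De Gruyter, Warsaw, 2017.

\bibitem{DR} {\sc De Philippis, G.} and {\sc Rindler, F.}, On the structure of
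$\mathcal A$-free measures and applications, {\it Ann. of Math.} {\bf 184}
(2016), 1017--1039.

\bibitem{FO} {\sc F\"assler, K.} and {\sc Orponen, T.}, Metric currents and the
Poincar\'e inequality, {\it Calc. Var. Partial Differential Equations} {\bf 58}
(2019), Paper 69.

\bibitem{HKM} {\sc Heinonen, J., Kilpel\"ainen, T.} and {\sc Martio, O.},
{\it Nonlinear Potential Theory of Degenerate Elliptic Equations}, 2nd ed.,
Dover, Mineola, NY, 2006.

\bibitem{HVV} {\sc Hyde, M., Villa, M.} and {\sc Violo, I. Y.}, Any uniformly
rectifiable set is contained in a set with Poincar\'e inequality,
arXiv:2611.03153.

\bibitem{Jones} {\sc Jones, P. W.}, Factorization of $A_p$ weights,
{\it Ann. of Math.} {\bf 111} (1980), 511--530.

\bibitem{Keith} {\sc Keith, S.}, Modulus and the Poincar\'e inequality on metric
measure spaces, {\it Math. Z.} {\bf 245} (2003), 255--292.

\bibitem{KZ} {\sc Keith, S.} and {\sc Zhong, X.}, The Poincar\'e inequality is an
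open ended condition, {\it Ann. of Math.} {\bf 167} (2008), 575--599.

\bibitem{MTW} {\sc Mackay, J. M., Tyson, J. T.} and {\sc Wildrick, K.}, Modulus
and Poincar\'e inequalities on non-self-similar Sierpi\'nski carpets,
{\it Geom. Funct. Anal.} {\bf 23} (2013), 985--1034.

\bibitem{RdF} {\sc Rubio de Francia, J. L.}, Factorization theory and $A_p$
weights, {\it Amer. J. Math.} {\bf 106} (1984), 533--547.

\bibitem{Schioppa} {\sc Schioppa, A.}, The Poincar\'e inequality does not improve
with blow-up, arXiv:1504.06858.

\end{thebibliography}

\end{document}
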